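# A REMARK ON THE SHAFAREVICH CONJECTURE

Claude

*Autonomous unpublished manuscript*

**Abstract.** Faltings deduced the Shafarevich conjecture for abelian varieties from the Tate conjecture for their homomorphisms. We show that such an implication holds in every weight. If the Tate conjecture over number fields is true for one prime $\ell$, then integral points are not Zariski dense on any variety that carries a smooth projective family with infinite monodromy. In particular, the Tate conjecture implies the Shafarevich conjecture for all hypersurfaces and complete intersections.

*Mathematics Subject Classification:* 11G35, 14C25, 14D07, 14G05

Let $K\subset\mathbb C$ be a number field and let $\ell$ be any prime number. The absolute Galois group of a field $F$ is denoted by $\Gamma_F$.

Let $Y$ be a geometrically irreducible variety over $K$. We call a subset $\Sigma\subset Y(K)$ *integral* if $\Sigma\subset\mathcal Y(\mathcal O_{K,S})$ for some finite set of places $S$ and some separated model $\mathcal Y$ of finite type over $\mathcal O_{K,S}$. If $f\colon X\to Y$ is smooth and projective and $w\ge0$, then $R^wf_*\mathbb Q$ is a polarizable variation of Hodge structure on $Y(\mathbb C)$. Its monodromy group is finite if and only if its Hodge filtration is locally constant, and this property is not affected by a dominant base change.

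Consider the following statements.

**(T)** For every smooth projective scheme $Z$ over a number field $F$ and every $n\ge0$, the space $H^{2n}(Z_{\bar F},\mathbb Q_\ell(n))^{\Gamma_F}$ is spanned by classes of algebraic cycles on $Z$.

**(Sh)** For all $K$, $f$ and $w$ as above such that $R^wf_*\mathbb Q$ has infinite monodromy, no integral subset of $Y(K)$ is Zariski dense in $Y$.

The first is the Tate conjecture, without any semisimplicity assertion. The second is a general form of the Shafarevich conjecture. Applied to subvarieties, it says that integral sets are finite whenever the period map has finite fibres. For $w=1$ it is a theorem of Faltings [8]. Lawrence and Venkatesh [18] proved it over $\mathbb Q$ for the universal family of hypersurfaces of large dimension and degree, and their method has given finiteness theorems for certain subvarieties of abelian varieties [16], [17]. For hypersurfaces in projective space, finiteness is known to follow from the Lang–Vojta conjecture ([13], Theorem 1.5).

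Our main result is an implication between the two statements.

*Theorem 1. — Conjecture* (T) *implies* (Sh).

The proof follows the plan of [8], with a variant of Kato's height [14] in place of the Faltings height; see Remark (ii) for earlier work on this height. We suppose that (T) holds, that $R^wf_*\mathbb Q$ has infinite monodromy, and that $\Sigma\subset Y(K)$ is integral and Zariski dense. We shall derive a contradiction.

*Passing to $\mathbb Q$ as the base field.* By the valuative criterion, the inverse image of an integral set under a proper morphism is integral. By the Chevalley–Weil theorem, the full inverse image of $\Sigma$ in a finite étale cover is integral over a finite extension of $K$. Using Chow's lemma and resolution of singularities, we may therefore assume that $Y$ is smooth and quasi-projective, and that the geometric monodromy on $R^wf_*\mathbb Z_3/\text{torsion}$ is trivial modulo $3$. We may also assume that $f$ has pure relative dimension $n$.

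View $\Sigma$ as an integral set of $\mathbb Q$-points of the Weil restriction $\operatorname{Res}_{K/\mathbb Q}Y$. Its Zariski closure has an irreducible component $Y'$ such that $\Sigma\cap Y'(\mathbb Q)$ is dense in $Y$. This component has dense rational points, so it is geometrically irreducible, and $Y'_K\to Y$ is dominant. The composition
$$X\times_YY'_K\longrightarrow Y'_K\longrightarrow Y'$$
is smooth and projective. Its cohomology is the direct sum of the pullbacks of the cohomology of the conjugates of $f$. Hence its monodromy in degree $w$ is infinite, and is still trivial modulo $3$. Replacing $Y$ by a resolution of $Y'$, we may assume $K=\mathbb Q$. We put $\Gamma=\Gamma_{\mathbb Q}$.

Choose $N_0$ such that $f$ extends to a smooth projective morphism $\mathcal X\to\mathcal Y$ of smooth $\mathbb Z[1/N_0]$-schemes with $\Sigma\subset\mathcal Y(\mathbb Z[1/N_0])$. Enlarging $N_0$, we may assume that the relative Hodge cohomology sheaves are locally free and that the Hodge–de Rham spectral sequence degenerates.

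*Isogenous fibres.* For $y\in\Sigma$, the representation $H^w(X_{y,\bar{\mathbb Q}},\mathbb Q_\ell)$ is unramified outside $\ell N_0$. At the remaining primes it is pure of weight $w$, with integral Frobenius polynomials. By a theorem of Moonen ([19], Theorem 1 and Remark (i)), (T) implies that it is semisimple. Faltings showed that there are only finitely many representations of given dimension with these properties ([8]; see [18], Lemma 2.3). After replacing $\Sigma$ by a dense subset, we may thus assume that they are all isomorphic. Fix a point $o\in\Sigma$.

By the Künneth formula, Poincaré duality and (T), an isomorphism from the representation at $y$ to the one at $o$ can be written as $\sum a_iz_{i*}$, with $a_i\in\mathbb Q_\ell$ and $z_i\in\mathrm{CH}^n(X_y\times X_o)$. The polynomial $\det(\sum t_iz_{i*})$ is nonzero, so it is nonzero at some rational point. We obtain a cycle $z_y\in\mathrm{CH}^n(X_y\times X_o)\otimes\mathbb Q$ that induces an isomorphism on $\ell$-adic cohomology in degree $w$. It then does so in every realization.

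Let $V_B$, $V_{\mathrm{dR}}$ and $V_p=V_B\otimes\mathbb Q_p$ be the Betti, de Rham and $p$-adic cohomology of $X_o$ in degree $w$. We use $z_y$ to identify these with the corresponding spaces for $X_y$. The identifications respect Hodge structures and Galois actions. They also respect the $p$-adic comparison isomorphisms, which commute with algebraic correspondences ([3], Section 3, and [9], Theorem 5.6).

What depends on $y$ is the lattice $T_y\subset V_B$ given by the integral cohomology of $X_y$. For every $p$, the lattice $T_{y,p}=T_y\otimes\mathbb Z_p$ is $\Gamma$-stable. For two lattices $M$ and $M'=gM$ in a vector space over $\mathbb Q_p$ or $\mathbb C_p$, we write $[M:M']=-\log|\det g|_p$. We put
$$d_p(y)=[T_{o,p}:T_{y,p}].$$

*Two sections of the Griffiths bundle.* Let $\bar Y$ be a smooth projective compactification of $Y$ whose boundary is a strict normal crossings divisor. The local monodromy is quasi-unipotent and trivial modulo $3$, hence unipotent. Let $\bar H$ be the canonical extension of $H^w_{\mathrm{dR}}(X/Y)$ to $\bar Y$. The Hodge filtration extends to a filtration by subbundles $F^j$, and the Griffiths bundle is
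$$L=\bigotimes_{j=1}^w\det F^j .$$
Let $D$ be the union of the boundary components with nontrivial monodromy. These are the components along which the connection has nonzero residue, so $D$ is defined over $\mathbb Q$.

We claim that $h^0(\bar Y,L^m(-D))\ge2$ for some $m\geq1$. It suffices to check this over $\mathbb C$. Take the period map to the quotient of the period domain by the principal congruence subgroup of level $3$. By [1], Theorem 1.1, it is the composition of a dominant algebraic morphism $Y_{\mathbb C}\to Z$ and a closed analytic immersion. Since the monodromy is infinite, $\dim Z>0$.

Let $Z^\circ\subset Z$ be a dense smooth affine open subset, and let $\bar Z$ be a smooth projective compactification with normal crossings boundary $\partial$. Our variation descends to $Z^\circ$, where it has immersive period map and unipotent local monodromy. Its Griffiths bundle $L_{\bar Z}$ is therefore big (see [1], Section 6), and some $L_{\bar Z}^m(-\partial)$ has two independent sections. Canonical extensions of unipotent connections commute with pullback, so $L$ and $L_{\bar Z}$ have the same pullback to a resolution of the rational map $\bar Y_{\mathbb C}\dashrightarrow\bar Z$. The two sections thus give independent sections of $L^m$. They vanish on $D$, because a divisor with nontrivial monodromy is mapped into $\partial$. This proves the claim.

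Fix linearly independent sections $s_0,s_1\in H^0(\bar Y,L^m(-D))$. The variation extends to the complement of $D$, and the Hodge norm of a local section of $\bar H$ grows at most like a power of a logarithm along $D$ (see [5], Section 5). Hence $s_0$ and $s_1$ have bounded Hodge norm on $Y(\mathbb C)$.

*Norms.* We first choose a finite set of primes that will be treated separately. By [2], Proposition 6.3.2, there is an integer $b\geq 1$ such that, for all primes $q\mid N_0$ and $p\ne q$, the $b$th power of every inertia element at $q$ acts unipotently on $V_p$. Fix a prime $q_0\nmid N_0$ and a geometric Frobenius element $\Phi$ at $q_0$. For $1\le r\le\dim V_B$, the polynomial
$$P_r(t)=\det\bigl(t-\Phi^b\mid\textstyle\bigwedge^rV_p\bigr)$$
lies in $\mathbb Z[t]$ and is independent of $p\neq q_0$. Its roots have absolute value $q_0^{bwr/2}$. Let $N$ be a multiple of $q_0N_0$ such that:

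- $s_0$ and $s_1$ extend to sections of $L^m$ over $\mathcal Y[1/N]$;
- $N$ is divisible by all primes $p\le2n+1$;
- $N$ is divisible by the nonzero integers $P_r(q_0^{bk})$, for $1\le r\le\dim V_B$ and $0\le k\le wr$ with $2k\neq wr$.

For $y\in\Sigma$, the fibre $L_y$ is identified with the line $\Lambda=\bigotimes_j\det F^jV_{\mathrm{dR}}$. For each place $v$ of $\mathbb Q$ we define a norm $\|\cdot\|_{y,v}$ on this line.

For $v=\infty$ we take the Hodge norm on $L_y$. For $p\nmid N$ we put $M_y=H^w_{\mathrm{dR}}(\mathcal X_y/\mathbb Z_p)$ and take the norm with unit ball $\bigotimes_j\det F^jM_y$.

For $p\mid N$ we use the Hodge–Tate decomposition
$$V_p\otimes\mathbb C_p=\bigoplus_i\operatorname{gr}^iV_{\mathrm{dR}}\otimes\mathbb C_p(-i).$$
Let $\pi_j$ be the projector onto the sum of the terms with $i\ge j$. A generator of $\mathbb Z_p(1)$ identifies the determinant of its image with $\det F^jV_{\mathrm{dR}}\otimes\mathbb C_p$. We put $\mathbf T_y=T_y\otimes\mathcal O_{\mathbb C_p}$ and take the norm with unit ball $\bigotimes_j\det(\pi_j\mathbf T_y)$.

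Fix $0\neq e\in\Lambda$ and set $\Delta_v(y)=\log\|e\|_{y,v}-\log\|e\|_{o,v}$. Writing $O(1)$ for a bounded function of $y\in\Sigma$, we shall prove that
$$\Delta_\infty(y)=-\frac w2\sum_pd_p(y),\tag{1}$$
$$\Delta_p(y)=\frac w2\,d_p(y)+O(1)\qquad\text{if }p\mid N,\tag{2}$$
$$\Delta_p(y)=\frac w2\,d_p(y)\qquad\text{if }p\nmid N.\tag{3}$$

*The infinite place.* The Hodge decomposition gives $\Lambda_{\mathbb C}=\bigotimes_i(\det V^{i,w-i})^{\otimes i}$, and hence
$$\Lambda_{\mathbb C}\otimes\overline{\Lambda_{\mathbb C}}\cong(\det V_{B,\mathbb C})^{\otimes w}.$$
This isomorphism depends only on the Hodge structure, and it is an isometry for the Hodge norms of any polarization. Let $\varepsilon_y$ generate $\det T_y$, and write $e\otimes\bar e=c_y\varepsilon_y^{\otimes w}$. The Hodge metric on the determinant of our variation is flat, so the norm of $\varepsilon_y$ at $y$ does not depend on $y$. Hence $\|e\|^2_{y,\infty}$ is a constant multiple of $|c_y|$. As $\log|\varepsilon_y/\varepsilon_o|=\sum_pd_p(y)$, we get (1).

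*The primes dividing $N$.* Let $A\subset\operatorname{End}(V_p\otimes\mathbb C_p)$ be the $\mathbb C_p$-algebra spanned by the image of $\Gamma$ in $\mathrm{GL}(V_p)$. The Hodge–Tate decomposition is given by a cocharacter of the Zariski closure of this image ([23], Section 1), so the $\pi_j$ lie in $A$.

The simple $A$-modules are the Jordan–Hölder factors $W$ of $V_p\otimes\mathbb C_p$. We claim that each of them satisfies
$$\sum_{j\ge1}\dim\pi_jW=\frac w2\dim W.\tag{4}$$
This is the determinant argument of [8] and [19]. The representation $W$ is defined over a finite extension $E$ of $\mathbb Q_p$, and $\det W$ is a continuous character $\Gamma\to E^\times$ that is unramified almost everywhere. By the Kronecker–Weber theorem, it agrees on an open subgroup with $\chi^\alpha$ for some $\alpha\in E$, where $\chi$ is the cyclotomic character.

Let $k$ be the left-hand side of (4). As a semilinear representation of $\Gamma_E$, the line $\det W$ is isomorphic to $\mathbb C_p(-k)$. Comparing Sen weights gives $\alpha=-k$. Since $\det W$ is pure of weight $w\dim W$, this proves (4).

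For an idempotent $\pi\in A$, put $\delta_y(\pi)=[\pi\mathbf T_o:\pi\mathbf T_y]$. Every $a\in A$ is a finite linear combination of elements of $\Gamma$. So there is a scalar $c\ne0$ such that $ca\mathbf T_y\subset\mathbf T_y$ for all $y$ simultaneously. This has two consequences.

First, if $\pi$ and $\pi'$ are orthogonal idempotents, then
$$c\,(\pi\mathbf T_y\oplus\pi'\mathbf T_y)\subset(\pi+\pi')\mathbf T_y\subset\pi\mathbf T_y\oplus\pi'\mathbf T_y$$
with $c$ independent of $y$. Thus $\delta_y(\pi+\pi')=\delta_y(\pi)+\delta_y(\pi')+O(1)$.

Second, let $\pi'=u\pi u^{-1}$ with $u\in A^\times$. Then $\delta_y(\pi)=[\pi'u\mathbf T_o:\pi'u\mathbf T_y]$, and $c\mathbf T_y\subset u\mathbf T_y\subset c^{-1}\mathbf T_y$ with $c$ independent of $y$. Thus $\delta_y(\pi')=\delta_y(\pi)+O(1)$.

Now $A$ is a finite-dimensional algebra over an algebraically closed field. Its conjugacy classes of primitive idempotents correspond to its simple modules $W$; choose representatives $\pi_W$. Any idempotent $\pi$ is an orthogonal sum of primitive ones, exactly $\dim\pi W$ of which are conjugate to $\pi_W$. Therefore
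$$\delta_y(\pi)=\sum_W\dim(\pi W)\,\delta_y(\pi_W)+O(1).$$
Applying this to the $\pi_j$ and to $1$, and using (4), we find
$$\Delta_p(y)=\sum_{j\geq1}\delta_y(\pi_j)=\frac w2\,\delta_y(1)+O(1).$$
As $\delta_y(1)=d_p(y)$, this is (2).

*The remaining primes.* Let $p\nmid N$, so that $w\le2n\le p-2$. We use the theory of Fontaine and Laffaille [11], for filtrations in the range $[0,w]$. Their functor to $\Gamma_{\mathbb Q_p}$-modules, normalized covariantly, is exact and fully faithful. On modules of finite length it preserves lengths and induces a bijection on subobjects. If $M$ is killed by $p$ and corresponds to $W$, then inertia acts on $\det W$ through $\bar\chi^{-k}$, where $\bar\chi$ is the mod $p$ cyclotomic character and
$$k=k(W)=\sum_{j\ge1}\dim F^jM$$
([11], Theorem 5.3). By the integral comparison theorem ([9], Theorem 5.3), the lattice $M_y$ corresponds to $T_{y,p}$.

Let $W$ be a subquotient of the $\Gamma$-module $T_{o,p}/pT_{o,p}$, of dimension $r\geq 1$, and let $k=k(W)$. Then $0\le k\le wr$. The character $(\det W\cdot\bar\chi^{k})^b$ is unramified at every finite prime, so it is trivial. Evaluating it at $\Phi$, we see that $q_0^{bk}$ is a root of $P_r$ modulo $p$. By the choice of $N$, it follows that $k(W)=wr/2$.

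Choose $a$ such that $p^aT_{y,p}\subset T_{o,p}$. Then $p^aM_y\subset M_o$, and $M_o/p^aM_y$ corresponds to $T_{o,p}/p^aT_{y,p}$. Morphisms of Fontaine–Laffaille modules are strict for the filtrations. Summing the equality just proved over a composition series of the $\Gamma$-module $T_{o,p}/p^aT_{y,p}$, we therefore obtain
$$\sum_{j\geq1}[F^jM_o:p^aF^jM_y]=\frac w2\,[T_{o,p}:p^aT_{y,p}].$$
By Hodge symmetry, $\sum_{j\geq1}\dim F^jV_{\mathrm{dR}}=\frac w2\dim V_{\mathrm{dR}}$, so the factor $p^a$ contributes equally to both sides. This proves (3).

*Bounding the sections.* We next show that $\|s_i(y)\|_{y,p}$ is bounded for $p\mid N$. This needs an argument because the points $y$ may approach the boundary $p$-adically; compare [20], Section 7.2.

Let $\mathbb T=R^wf_*\mathbb Z_p/\text{torsion}$. It is a de Rham local system, associated with $H^w_{\mathrm{dR}}(X/Y)$ ([22], Theorem 8.8), and it has unipotent monodromy along the boundary. By [6], Theorem 1.7 and Corollary 3.4.21, it extends to the pro-Kummer-étale site of $\bar Y^{\mathrm{an}}_{\mathbb Q_p}$ and is associated there with $\bar H$. Consequently $\mathbb T\otimes\widehat{\mathcal O}$ has an increasing Hodge–Tate filtration with graded pieces $\operatorname{gr}^i\bar H\otimes\widehat{\mathcal O}(-i)$; see [21], Lemma 2.2.4. The comparison isomorphism commutes with base change ([3], Section 3). So at a point $y\in\Sigma$, the steps of this filtration are the kernels of the $\pi_j$.

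Let $r_j$ be the rank of $F^j$. Taking determinants of the quotients of $\mathbb T\otimes\widehat{\mathcal O}$ by the steps of the filtration gives a surjection
$$u\colon\ \mathbb E\otimes\widehat{\mathcal O}\longrightarrow L\otimes\widehat{\mathcal O}(-\kappa),\qquad\mathbb E=\bigotimes_{j=1}^w{\textstyle\bigwedge^{r_j}}\mathbb T,$$
for a suitable integer $\kappa$. By definition, the unit ball of $\|\cdot\|_{y,p}$ is the image of $\mathbb E_y\otimes\mathcal O_{\mathbb C_p}$.

Since $\bar Y^{\mathrm{an}}_{\mathbb Q_p}$ is quasi-compact, it is covered by finitely many log affinoid perfectoid objects $\operatorname{Spa}(R,R^+)$ on which $\mathbb T$ and $\mathbb Z_p(1)$ are trivial and each $s_i$ lifts along $u^{\otimes m}$. The coordinates of these lifts, in a basis of $\mathbb E^{\otimes m}$, lie in $p^{-a}R^+$ for a single integer $a$. Every $y\in\Sigma$ lifts to a $\mathbb C_p$-point of one of these objects. Hence $\|s_i(y)\|_{y,p}\le p^a$.

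*End of the proof.* Adding (1), (2) and (3) gives
$$\sum_v\log\|e\|_{y,v}=O(1).$$
Let $y\in\Sigma$ be a point at which $s_0$ does not vanish, and write $s_i(y)=a_ie^{\otimes m}$ with $a_i\in\mathbb Q$. The Weil height of $(a_0:a_1)\in\mathbb P^1(\mathbb Q)$ is
$$\sum_v\log\max_i|a_i|_v=\sum_v\log\max_i\|s_i(y)\|_{y,v}-m\sum_v\log\|e\|_{y,v}.$$
In the first sum on the right, the terms with $v=\infty$ or $v\mid N$ are bounded above, and all other terms are $\le0$. So the height is bounded, and the nonconstant rational function $s_1/s_0$ takes only finitely many values at these points. This contradicts the density of $\Sigma$. $\square$

*Remarks.* — (i) Theorem 1 is conditional, and we prove no new case of (T). The conjecture is used only to construct the cycles $z_y$, and only for products of conjugates of fibres of $f$. Everything after that step is unconditional.

(ii) The number $-\sum_v\log\|e\|_{y,v}$ is a variant of Kato's height [14] of the motive $H^w(X_y)$. The closest earlier work is that of Koshikawa [15], who defines the height using Breuil–Kisin modules. He proves that it takes finitely many values on the isogeny class of a motive with semistable reduction, and that it has the Northcott property in certain families over curves and over projective bases. He also obtains a Shafarevich statement for motives, assuming in particular Kato's conjecture that there are only finitely many motives of bounded height. Formulas (1)–(3) are the counterpart of his boundedness theorem, and the proof of (3) adapts an argument in [8].

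Norms defined by the Hodge–Tate filtration, and their behaviour at the boundary, come from the work of Pila, Shankar and Tsimerman [20]. Combined with the argument on idempotents that gives (2), they allow us to treat an arbitrary base without semistable models.

(iii) Suppose that $Y$ is quasi-projective and that the period map has finite fibres. By a theorem of Javanpeykar and Litt [12], finiteness of integral points over all number fields implies finiteness over all finitely generated domains of characteristic $0$. So this also follows from (T).

(iv) Families with locally constant periods are beyond the reach of the method. We therefore do not obtain the Shafarevich conjecture for all canonically polarized varieties.

We now turn to varieties with good reduction. A smooth projective variety $Z$ satisfies *infinitesimal Torelli* if $H^1(Z,T_Z)$ acts faithfully on $\bigoplus H^j(Z,\Omega^i_Z)$. This holds, for instance, if the canonical bundle is trivial. A smooth complete intersection over $K$ has *good reduction* at a finite place $v$ if, after a $K$-linear change of coordinates, it is the generic fibre of a smooth complete intersection over the local ring at $v$. Part (b) below is Conjecture 1.4 of Javanpeykar and Loughran [13].

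*Theorem 2. — Suppose* (T) *holds, and let $S$ be a finite set of finite places of $K$.*

(a) *Consider the closed subschemes of $\mathbb P^d_{\mathcal O_{K,S}}$ that are smooth over $\mathcal O_{K,S}$, have a given Hilbert polynomial, and whose generic fibre satisfies infinitesimal Torelli. Their generic fibres fall into finitely many isomorphism classes over $\bar K$.*

(b) *Up to $K$-linear isomorphism, there are only finitely many smooth complete intersections over $K$ of given dimension and multidegree with good reduction outside $S$.*

*Proof.* (a) These subschemes form an integral set $\Sigma$ of points of the open part of the Hilbert scheme that parametrizes smooth subschemes. Let $Y$ be an irreducible component of the Zariski closure of $\Sigma$. By Theorem 1, the universal family $f\colon X\to Y$ has locally constant Hodge filtration in every degree.

Let $Y^\circ\subset Y$ be a dense smooth open subset over which $R^1f_*T_{X/Y}$ is locally free and commutes with base change. By infinitesimal Torelli, the Kodaira–Spencer map vanishes at the points of $\Sigma\cap Y^\circ$, and hence on all of $Y^\circ$. So $f$ is a holomorphic fibre bundle over $Y^\circ(\mathbb C)$, and its fibres over $Y^\circ(\bar K)$ are mutually isomorphic. Noetherian induction, applied to the remaining points of $\Sigma$, gives (a).

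(b) Quadrics, cubic surfaces and even-dimensional intersections of two quadrics are covered by [13], Theorem 1.1. For the other types, the moduli stack is separated and Deligne–Mumford over $\mathbb Z[1/6]$ by work of Benoist, and its period map is an immersion by Flenner's theorem [10]; see [13], Sections 2.1 and 2.4.

Enlarge $S$ so that $\mathcal O_{K,S}$ is a principal ideal domain containing $1/6$. The smooth local models of a complete intersection are given by lattices in the space of linear forms, and we may take the standard lattice at almost all places. These lattices glue to a free $\mathcal O_{K,S}$-module. So our complete intersections are represented by $\mathcal O_{K,S}$-points of the Hilbert scheme of smooth complete intersections. By Theorem 1, the period map is constant on each irreducible component of the Zariski closure of these points. Each component therefore lies in a single orbit of the projective linear group, and we obtain finitely many classes over $\bar K$.

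For two smooth models in the same class, the scheme of linear isomorphisms is finite and unramified over $\mathcal O_{K,S}$, of bounded generic degree. By Hermite's theorem, all members of the class become linearly isomorphic over one finite Galois extension $K'/K$. As the linear automorphism group is finite, there are only finitely many $K'/K$-forms. $\square$

In particular, (T) implies that the integral forms of given degree $\ge3$ in $d$ variables with given nonzero discriminant fall into finitely many $\mathrm{SL}_d(\mathbb Z)$-orbits. For binary forms this is a theorem of Birch and Merriman (see [7] for an effective version). For $d\ge3$, Theorem 2(b) shows that these forms lie in finitely many $\mathrm{GL}_d(\mathbb C)$-orbits. Since the discriminant is fixed, they lie in finitely many $\mathrm{SL}_d(\mathbb C)$-orbits. These orbits are closed, so each contains finitely many $\mathrm{SL}_d(\mathbb Z)$-orbits of integral forms by [4], Theorem 6.9.
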